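\documentclass{article}
\usepackage{amsmath,amssymb,theorem}

\numberwithin{equation}{section}
\newtheorem{thms}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}}

\newcommand{\pf}{\noindent\textbf{Proof: }}
\newcommand{\epf}{\hfill$\blacksquare$\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\epsilon}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\begin{center}
\large Sharp Boundary Regularity for Biholomorphisms of Convex Domains
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every biholomorphism between bounded convex domains of class $C^{k,\theta}$, with $k\geq2$ and $0<\theta<1$, extends to a $C^{k-1,\theta}$ diffeomorphism of the closures. No condition is placed on the type of the boundaries, and they may contain analytic discs. For $M$-convex domains the loss drops from one derivative to $1-1/M$. We construct explicit examples showing that these exponents cannot be improved.
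\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we shall determine how much of the smoothness of the boundary is inherited by a biholomorphism between bounded convex domains in $\C^n$. Throughout, $m>2$ is a real number that is not an integer, and $C^m$ denotes the corresponding H\"older class.

In the plane nothing is lost. By the theorem of Kellogg and Warschawski \cite{Pommerenke}, a conformal map between bounded $C^m$ domains is $C^m$ up to the boundary. The theory in several variables began with Fefferman \cite{Fefferman}, who treated strictly pseudoconvex domains with $C^\infty$ boundary. Other proofs, better suited to finite smoothness, were found by Nirenberg, Webster and Yang \cite{NWY} and by Lempert \cite{Lempert}. For strictly pseudoconvex $C^m$ domains Pinchuk and Khasanov \cite{PK} obtained $C^{m-1}$ regularity, and Khurumov \cite{Khurumov} reached the optimal exponent $m-\frac12$; see also the survey \cite{PSS}.

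Much less is known when the Levi form degenerates. For convex domains with $C^\infty$ boundary, smooth extension follows from the estimates of Boas and Straube \cite{BS} for the $\bar\partial$-Neumann problem and the theorem of Bell and Ligocka \cite{BL}. That proof passes through Sobolev spaces and does not give a precise count of derivatives. Geometric methods need little smoothness, and with them Mercer \cite{Mercer2}, Zimmer \cite{Zimmer}, and Bracci, Gaussier and Zimmer \cite{BGZ} obtained continuous or H\"older extension. Their hypotheses exclude analytic discs from the boundary. We know of no earlier determination of the optimal exponent for weakly convex domains, nor of a proof that a biholomorphism between arbitrary convex $C^{2,\theta}$ domains is $C^1$ up to the boundary.

The problem is difficult because it is not elliptic. A map into $\C^n$ is subject to just one real boundary condition, and this controls only the component of its derivatives transverse to the boundary. In the strictly pseudoconvex case the tangential components are recovered by inverting the Levi form. Here the Levi form may vanish on an open set. Moreover we do not know at the outset that the map has continuous boundary values.

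We shall treat the two kinds of component separately. The transverse component is governed by a Dirichlet problem for the Laplacian. For the tangential components we regard each derivative of the map as a holomorphic vector field. If its transverse component is small then its flow exists for a long complex time, and on a bounded domain this forces the whole field to be small. The step costs exactly one derivative, and by itself it would only return the regularity that we started with. However the same flow produces large discs close to the boundary, and by convexity the Hessian of the distance function nearly vanishes in their directions. This supplies a small gain, which we shall iterate.

The derivative spent on the tangential components is really lost. In contrast with the strictly pseudoconvex case, no part of it can be recovered in general, even when one of the two domains is $C^\infty$. Between these extremes there is a scale of exponents. Following Mercer \cite{Mercer1}, call a convex domain \emph{$M$-convex} if every complex affine disc in it, with centre at distance $\delta$ from the boundary, has radius at most $C\delta^{1/M}$. Our main theorem is the following.

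\begin{thms}\label{A}
Let $\Omega_1,\Omega_2\subset\C^n$ be bounded convex domains with $C^m$ boundary, where $m>2$ is not an integer. Let $F\colon\Omega_1\to\Omega_2$ be a biholomorphism.
\begin{enumerate}
\item $F$ extends to a $C^{m-1}$ diffeomorphism from $\overline\Omega_1$ to $\overline\Omega_2$.
\item If one of the domains is $M$-convex and $m-1+1/M$ is not an integer, then the extension is a $C^{m-1+1/M}$ diffeomorphism.
\end{enumerate}
\end{thms}

Planar convex domains are $1$-convex and strongly convex domains are $2$-convex. Thus (b) gives the Kellogg--Warschawski exponent in the first case and Khurumov's exponent in the second. The companion result shows that Theorem \ref{A} is sharp.

\begin{thms}\label{B}
Let $n\geq2$ and let $m>2$ be a non-integer.
\begin{enumerate}
\item There are $\Omega_1,\Omega_2,F$ as in Theorem \ref{A}, with $\partial\Omega_1$ of class $C^\infty$, such that $F\notin C^s(\overline\Omega_1)$ for every $s>m-1$.
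\item Let $M\geq2$ be an even integer such that $m-1+1/M$ is not an integer. There are $\Omega_1,\Omega_2,F$ as in Theorem \ref{A}, with $\Omega_1$ real analytic and $M$-convex, such that $F\notin C^s(\overline\Omega_1)$ for every $s>m-1+1/M$.
\end{enumerate}
\end{thms}

Both theorems are proved in Section \ref{S:Main}. We make no use of the Bergman kernel or the $\bar\partial$-equation, so letting $m\to\infty$ also gives an elementary proof of smooth extension for $C^\infty$ convex domains. Convexity is used in an essential way, and we make no claim about general pseudoconvex domains.

\section{Convex Domains and the Distance to the Boundary}\label{S:Convex}

We fix the constants
\[ \alpha=\min\{m-2,1\},\qquad \gamma=\frac{\alpha}{2+2\alpha}.\]
For a covector $\xi$ and a vector $V$ we write $\xi\cdot V=\sum\xi_jV_j$. We set $\partial_j=\partial/\partial z_j$ and $\partial f=(\partial_1f,\dots,\partial_nf)$, while $\nabla^jf$ denotes the array of real partial derivatives of order $j$. The notation $f\lesssim g$ means $f\leq Cg$, and $f\approx g$ means $f\lesssim g\lesssim f$. The constant may depend on the domains, the map, the exponents and the order of differentiation, but never on the points or vectors involved.

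In this section and the next, $\Omega$ is a bounded convex domain with $C^m$ boundary and $d(z)$ is the distance from $z$ to $\partial\Omega$.

\begin{defn}
For a non-integer $a\in\mathbb{R}$, the space $\Hs^a(\Omega)$ consists of all $f\in C^\infty(\Omega)$ such that $|\nabla^jf|\lesssim1+d^{a-j}$ for every $j\geq0$.
\end{defn}

If $a>0$ then $\Hs^a(\Omega)\subset C^a(\overline\Omega)$. This and the other standard facts that we need about these spaces are collected in the appendix.

For each $z\in\Omega$ choose a nearest boundary point $\pi(z)$, and let $\nu(z)$ be the inner unit normal at $\pi(z)$. Put
\[ \ell_z(x)=\overline{\nu(z)}\cdot(x-\pi(z)).\]
We write $\ell'$ for the linear part of a complex affine function $\ell$. Thus $|\ell_z'|=1$ and $\ell_z(z)=d(z)$. There is a $\varrho>0$ such that for every $z$ the ball of radius $\varrho$ about $c=\pi(z)+\varrho\nu(z)$ lies in $\Omega$. We then have
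\begin{equation}\label{E:Support}
d(x)\leq\re\ell_z(x)\leq d(x)+\frac{|x-\pi(z)|^2}{2\varrho},\qquad x\in\Omega.
\end{equation}
The first inequality is convexity. The second follows from $d(x)\geq\varrho-|x-c|$ and $2\varrho|x-c|\leq\varrho^2+|x-c|^2$.

The signed distance is of class $C^m$ near $\partial\Omega$, as its gradient is the $C^{m-1}$ map $\nu$ (see \cite{GT}, Section 14.6). Take the Whitney extension of its jet along $\partial\Omega$ (\cite{Stein}, Chapter VI, \S2), and modify it away from the boundary so that it is positive in $\Omega$. The result is a defining function $r$ with
\begin{equation}\label{E:r}
r\in\Hs^m(\Omega),\qquad r\approx d,\qquad \partial r(z)=\tfrac12\ell_z'+O\big(d(z)^{1+\alpha}\big).
\end{equation}
In particular $|\nabla^3r|\lesssim d^{\alpha-1}$ and $|\nabla^2r(x)-\nabla^2r(y)|\lesssim|x-y|^\alpha$.

We shall measure vectors in a norm adapted to the domain.

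\begin{defn}
For $z\in\Omega$ and $V\in\C^n$ set
\[ \|V\|_z=\sup_\ell\frac{|\ell'\cdot V|}{\re\ell(z)},\]
where $\ell$ runs over the complex affine functions with $\re\ell>0$ on $\Omega$.
\end{defn}

Since $\Omega$ is an intersection of open half-spaces, $\|V\|_z\leq1$ if and only if $z+\zeta V\in\Omega$ for all $|\zeta|<1$. Hence
\begin{equation}\label{E:Norm}
|V|\lesssim\|V\|_z,
\end{equation}
and $\Omega$ is $M$-convex precisely when
\begin{equation}\label{E:Mconvex}
|V|\lesssim d(z)^{1/M}\|V\|_z.
\end{equation}
The next lemma is the well known lower bound for the Kobayashi metric of a convex domain \cite{Graham}.

\begin{lemma}\label{L:Disc}
If $h\colon\{|\zeta|<\tau\}\to\Omega$ is holomorphic then $\|h'(0)\|_{h(0)}\leq2/\tau$.
\end{lemma}

\pf If $\re\ell>0$ on $\Omega$ then $\ell\circ h$ maps the disc into the right half-plane. The Schwarz lemma gives $|\ell'\cdot h'(0)|\leq2\re\ell(h(0))/\tau$.
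\epf

\section{Tangential Estimates}\label{S:Tangential}

We refer to $\partial r\cdot Y$ as the transverse component of a vector field $Y$. For holomorphic fields it controls all the other components. The following lemma is a quantitative form of H.~Cartan's theorem that a bounded domain admits no non-trivial holomorphic action of $\C$.

\begin{lemma}\label{L:Flow}
Suppose $Y\colon\Omega\to\C^n$ is holomorphic and $|\partial r\cdot Y|\lesssim d^a$ for some $a\in\mathbb{R}$. Then
\[ \|Y(z)\|_z\lesssim d(z)^{a-1}.\]
\end{lemma}

\pf Fix $z$ and put $r_0=r(z)$. On the compact set $K=\{x\in\Omega:|r(x)-r_0|\leq r_0/2\}$ we have $|\partial r\cdot Y|\leq E:=Cr_0^a$. Set $\tau=r_0/(4E)$.

Let $h$ be the local holomorphic solution of $h'=Y(h)$ with $h(0)=z$. Along any ray from the origin, the derivative of $r\circ h$ has modulus at most $2E$ for as long as $h$ stays in $K$. Thus if $h$ is defined on $\{|\zeta|<\tau'\}$ with $\tau'\leq\tau$, it maps this disc into $K$. Solutions with initial value in $K$ exist on discs of a fixed radius, so by uniqueness $h$ extends to a larger disc. Hence $h$ is defined on all of $\{|\zeta|<\tau\}$. Lemma \ref{L:Disc} now gives $\|Y(z)\|_z\leq8E/r_0$.
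\epf

The second estimate is the source of the gain in both of our iterations. It relies on the normalisation \eqref{E:r}, and need not hold for other defining functions.

\begin{lemma}\label{L:Hessian}
Let $D$ be a real partial derivative of first order. For all $z\in\Omega$ and $V\in\C^n$,
\[ |\nabla^2r(z)(V,\,\cdot\,)|+|(D\partial r)(z)\cdot V|\lesssim d(z)^\gamma\|V\|_z.\]
\end{lemma}

\pf We may assume $\|V\|_z=1$. Put $\delta=d(z)$ and $x=z+tV$ with $0<t<1$. Then $x\in\Omega$ and $d(x)\leq\re\ell_z(x)\leq2\delta$, so $\re\ell_z(\pi(x))\leq4\delta$. The point $\pi(x)+\varrho\nu(x)-\varrho\nu(z)$ lies in $\overline\Omega$. Evaluating $\re\ell_z$ there gives
\[ 0\leq4\delta-\tfrac{\varrho}{2}|\nu(x)-\nu(z)|^2.\]
By \eqref{E:r} it follows that $|\nabla r(x)-\nabla r(z)|\lesssim\delta^{1/2}$. As $|V|\lesssim1$, Taylor's formula yields
\[ t\,|\nabla^2r(z)(V,\,\cdot\,)|\lesssim\delta^{1/2}+t^{1+\alpha}.\]
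Taking $t$ to be a small fixed multiple of $\delta^{1/(2+2\alpha)}$ bounds the first term. Now $2\re\big((D\partial r)\cdot V\big)$ is a component of $\nabla^2r(V,\,\cdot\,)$. The second term is therefore bounded by applying this result to $V$ and to $iV$.
\epf

\section{The Boundary Condition}\label{S:Boundary}

From now on $\Omega_1$, $\Omega_2$ and $F$ are as in Theorem \ref{A}, and $G=F^{-1}$. We write $d_i$ and $r_i$ for the distance and defining functions of $\Omega_i$, and abbreviate $d_1$ to $d$. The symbols $\pi$, $\nu$, $\ell_z$ and $\|\cdot\|_z$ refer to whichever domain contains the base point. The letter $v$ always denotes a constant unit vector in $\C^n$.

\begin{defn}
On $\Omega_1$ we define a holomorphic matrix $A$ and covector fields $b$ and $P$ by
\[ A=(F')^{-1}=G'\circ F,\qquad b=\partial r_1\cdot A,\qquad P=(\partial r_2)\circ F.\]
\end{defn}

Each $Av$ is a holomorphic vector field on $\Omega_1$ with transverse component $b\cdot v$. If $F$ were a $C^1$ diffeomorphism of the closures, then $b$ would be a real multiple of $P$ on $\partial\Omega_1$. The aim of this section is to establish this boundary condition with no regularity assumption on $F$.

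\begin{lemma}[Basic Estimate]\label{L:Basic}\hfill
\begin{enumerate}
\item $d_2\circ F\approx d$.
\item $\|A(z)v\|_z\lesssim d(z)^{-1}$ and $\|\partial_jA(z)v\|_z\lesssim d(z)^{-2}$.
\item $|\ell_z'\cdot A(z)|\lesssim1$, and $d_1\circ G$ is Lipschitz on $\Omega_2$.
\end{enumerate}
\end{lemma}

\pf Fix $z_*\in\Omega_1$. By Harnack's inequality and the Hopf lemma, every positive harmonic function $u$ on $\Omega_1$ satisfies $u\geq c\,u(z_*)\,d$, with $c>0$ independent of $u$. Apply this at $z$ to $u=\re\ell_{F(z)}\circ F$, for which $u(z_*)\geq d_2(F(z_*))$. We get $d_2(F(z))\gtrsim d(z)$. The same argument for $G$ completes (a).

The first half of (b) follows from (a) and Lemma \ref{L:Disc}, applied to $\zeta\mapsto G(F(z)+\zeta v)$. If $\re\ell>0$ on $\Omega_1$ and $|x-z|<d(z)/2$, then $\re\ell(x)\leq\frac32\re\ell(z)$. Hence $|\ell'\cdot A(x)v|\lesssim\re\ell(z)/d(z)$ for such $x$, uniformly in $\ell$. Cauchy's estimate gives the second half.

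Taking $\ell=\ell_z$ in the definition of the norm proves the first statement in (c). The function $d_1\circ G$ is locally Lipschitz, and at $F(z)$ it is touched from above by $\re\ell_z\circ G$. Where its gradient exists, it therefore has length $|\ell_z'\cdot A(z)|$. Since $\Omega_2$ is convex, this proves (c).
\epf

The next result is related to Lempert's theory of stationary discs and their dual maps \cite{Lempert}. We shall not need any extremal discs. We use only the contractions of $\Omega_2$ towards its interior points.

\begin{prop}\label{P:Boundary}
There is a bounded real function $\mu$ on $\Omega_1$ such that $b(z)-\mu(z)P(z)\to0$ uniformly as $d(z)\to0$.
\end{prop}

\pf Fix $z$ with $\delta=d(z)$ small. Put $x_0=\pi(z)$, $\ell=\ell_z$ and $\xi=\ell'\cdot A(z)$. We shall first show that
\begin{equation}\label{E:Almost}
\re\xi\cdot(w-F(z))\geq-C\delta^{1/3}\qquad\text{for all } w\in\Omega_2.
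\end{equation}

For $0\leq t\leq1$, convexity allows us to define a holomorphic self-map of $\Omega_1$ by
\[ \Phi_t=G\big(F+t(w-F)\big).\]
The function $u=\re\ell\circ\Phi_t-\re\ell$ is harmonic. By \eqref{E:Support} and Lemma \ref{L:Basic} (c),
\[ u(x)\geq d(\Phi_t(x))-d(x)-C|x-x_0|^2\geq-\min\{Ct,d(x)\}-C|x-x_0|^2.\]
Let $R>\delta$ and $U=\Omega_1\cap\{|x-x_0|<R\}$. The function
\[ h(x)=|x-x_0|^2+2n\,\re\ell(x)\,\big(R-\re\ell(x)\big)\]
is harmonic, and $h\geq|x-x_0|^2$ on $\overline U$. For a suitable $C$ the lower limit of $u+C(1+t/R^2)h$ is thus non-negative at every point of $\partial U$. Since $h(z)\lesssim R\delta$, the maximum principle gives
\begin{equation}\label{E:Lower}
u(z)\geq-C\big(R\delta+t\delta/R\big).
\end{equation}

By Lemma \ref{L:Basic} (a), the formula $f(t)=\ell(\Phi_t(z))$ defines a holomorphic function on a disc $\{|t|<c\delta\}$. It has positive real part, with $f(0)=\delta$ and $f'(0)=\xi\cdot(w-F(z))$. Therefore
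\[ u(z)=t\re f'(0)+O(t^2/\delta),\qquad 0\leq t\leq c\delta/2.\]
Comparing with \eqref{E:Lower} we find
\[ \re f'(0)\geq-C\Big(\frac{R\delta}{t}+\frac{\delta}{R}+\frac{t}{\delta}\Big).\]
The choice $R=\delta^{2/3}$, $t=\delta^{4/3}$ proves \eqref{E:Almost}.

Now let $q=\pi(F(z))$ and $\nu=\nu(F(z))$, and let $\varrho$ be the interior radius for $\Omega_2$. If $\xi\neq0$, let $w$ tend to the point $q+\varrho\nu-\varrho\bar\xi/|\xi|$ of $\overline\Omega_2$ in \eqref{E:Almost}. As $|\xi|\lesssim1$ and $|q-F(z)|\lesssim\delta$, we obtain $|\xi|-\re\xi\cdot\nu\lesssim\delta^{1/3}$. In all cases then
\[ \big|\xi-|\xi|\bar\nu\big|^2=2|\xi|\big(|\xi|-\re\xi\cdot\nu\big)\lesssim\delta^{1/3}.\]
Finally \eqref{E:r} and the bound $|A(z)|\lesssim\delta^{-1}$ give $b(z)=\frac12\xi+O(\delta^\alpha)$ and $P(z)=\frac12\bar\nu+O(\delta)$. We may take $\mu(z)=|\xi|$.
\epf

\section{H\"older Regularity}\label{S:Holder}

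In this section we show that $F$ is H\"older continuous with every exponent less than one. Proposition \ref{P:Boundary} is a boundary condition of Riemann--Hilbert type for $b$, and we exploit it through the following barrier estimate.

\begin{lemma}\label{L:Barrier}
Let $0<s<1$, $z\in\Omega_1$ and $x_0=\pi(z)$. Suppose the real function $u\in C^2(\Omega_1)$ satisfies
\[ |\Delta u|\leq d^{s-2},\qquad \limsup_{x\to y}|u(x)|\leq|y-x_0|^s\quad\text{for all }y\in\partial\Omega_1.\]
Then $|\nabla u(z)|\leq Cd(z)^{s-1}$, where $C$ depends only on $n$ and $s$.
\end{lemma}

\pf Choose $K$ with $Ks(1-s)>1+s(s+2n-2)$. If $u-|x-x_0|^s-Kd^s$ is positive somewhere, it attains its maximum at some $p\in\Omega_1$. Since $\re\ell_p\geq d$ with equality at $p$, the smooth function $u-|x-x_0|^s-K(\re\ell_p)^s$ also has a maximum at $p$. But $|p-x_0|\geq d(p)$, so its Laplacian at $p$ is positive, which is impossible.

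The same argument applies to $-u$. Thus $|u|\leq Cd(z)^s$ on the ball of radius $d(z)/2$ about $z$. The interior gradient estimate for Poisson's equation (\cite{GT}, Theorem 3.9) finishes the proof.
\epf

\begin{defn}
Let $0\leq\sigma<1$. We say that $(L_\sigma)$ holds if
\[ \|\partial_jA(z)v\|_z\lesssim d(z)^{\sigma-2},\qquad 1\leq j\leq n,\]
and the corresponding estimate holds on $\Omega_2$ for the matrix $(G')^{-1}=F'\circ G$.
\end{defn}

The hypotheses on $F$ and $G$ are symmetric, so $(L_0)$ holds by Lemma \ref{L:Basic} (b).

\begin{prop}\label{P:Low}
If $(L_\sigma)$ holds, $\sigma<s\leq\sigma+\gamma$ and $s<1$, then $(L_s)$ holds.
\end{prop}

\pf By \eqref{E:Norm} and Lemma \ref{L:Integrate} (a) we have $|A|\lesssim d^{\sigma-1}$. Let $D$ and $D'$ be real partial derivatives of first order. Since $A$ is holomorphic, $D'A$ equals $\partial_jA$ or $i\partial_jA$ for some $j$. Lemma \ref{L:Hessian} and \eqref{E:r} then give
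\begin{equation}\label{E:Two}
|(D\partial r_1)\cdot D'A|+|\nabla^3r_1|\,|A|\lesssim d^{\sigma+\gamma-2}+d^{\sigma+\alpha-2}\lesssim d^{s-2}.
\end{equation}
This bounds the gradient of $(D\partial r_1)\cdot A$. Integrating again,
\begin{equation}\label{E:One}
|(D\partial r_1)\cdot A|\lesssim d^{s-1}.
\end{equation}
The counterpart of \eqref{E:One} on $\Omega_2$ states that $|((D\partial r_2)\circ F)\cdot F'|\lesssim d^{s-1}$. By the chain rule $|\nabla P|\lesssim d^{s-1}$, and so $P\in C^s(\overline\Omega_1)$.

Next we estimate the transverse component $g=b\cdot v=\partial r_1\cdot Av$. As $A$ is holomorphic, \eqref{E:One} and \eqref{E:Two} imply
\[ |\bar\partial g|\lesssim d^{s-1},\qquad|\Delta g|\lesssim d^{s-2}.\]
Fix $z$ and put $x_0=\pi(z)$. Multiplying $v$ by a constant of modulus one does not change $|\partial g(z)|$, so we may assume that $P(x_0)\cdot v$ is real. By Proposition \ref{P:Boundary}, as $x$ tends to the boundary
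\[ \im g(x)=\mu(x)\,\im\big((P(x)-P(x_0))\cdot v\big)+o(1).\]
Lemma \ref{L:Barrier} therefore applies to a fixed multiple of $\im g$, and $|\nabla\im g(z)|\lesssim d(z)^{s-1}$. From the identity $\partial_jg=2i\,\partial_j\im g+\overline{\bar\partial_jg}$ we conclude that $|\partial g|\lesssim d^{s-1}$ on $\Omega_1$.

Together with \eqref{E:One} this shows that
\[ \partial r_1\cdot(\partial_jA)v=\partial_jg-(\partial_j\partial r_1)\cdot Av=O(d^{s-1}).\]
Now apply Lemma \ref{L:Flow} to the holomorphic field $(\partial_jA)v$. This proves the estimate in $(L_s)$ on $\Omega_1$, and the estimate on $\Omega_2$ follows by symmetry.
\epf

\begin{cor}\label{C:Holder}
For every $\e>0$ and $j\geq1$ we have $|\nabla^jF|\lesssim d^{1-j-\e}$.
\end{cor}

\pf We may assume $\e<1$. Finitely many applications of Proposition \ref{P:Low} give $(L_{1-\e})$. By \eqref{E:Norm} and integration, $|F'\circ G|\lesssim d_2^{-\e}$. Lemma \ref{L:Basic} (a) and Cauchy's estimates complete the proof.
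\epf

\section{Higher Transverse Regularity}\label{S:Higher}

The map is now regular enough for us to work directly with the function
\[ \psi=r_2\circ F.\]
By Lemma \ref{L:Basic} (a) it is continuous on $\overline\Omega_1$ and vanishes on the boundary. If $D$ is a real partial derivative of order $J\geq2$, the chain rule gives
\begin{equation}\label{E:Chain}
D\psi=2\re(P\cdot DF)+\sum\big((\nabla^lr_2)\circ F\big)(D_1F,\dots,D_lF).
\end{equation}
In each term of the sum $l\geq2$, and the $D_i$ are real partial derivatives whose orders $j_1\geq\dots\geq j_l\geq1$ add up to $J$.

\begin{defn}
We denote by $R_J$ the total of the absolute values of all the terms in the sum in \eqref{E:Chain}, taken over all $D$ of order $J$. We say that $(K_s)$ holds if, for all sufficiently large $j$ and all $D$ of order $j$,
\[ \|DF(z)\|_{F(z)}\lesssim d(z)^{s-j}.\]
\end{defn}

By \eqref{E:Norm} and Lemma \ref{L:Integrate} (c), if $s$ is not an integer then $(K_s)$ implies $F\in\Hs^s(\Omega_1)$.

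\begin{lemma}\label{L:Transverse}\hfill
\begin{enumerate}
\item Let $2<a\leq m$ with $a$ not an integer. If $R_J\lesssim d^{a-J}$ for all large $J$, then $\psi\in\Hs^a(\Omega_1)$ and $(K_{a-1})$ holds.
\item Suppose $R_J\lesssim d^{2-J-\e}$ for all $J\geq2$ and $\e>0$. Then $\|DF(z)\|_{F(z)}\lesssim d(z)^{1-J-\e}$ for all $D$ of order $J\geq2$ and all $\e>0$.
\end{enumerate}
\end{lemma}

\pf Since $F$ is harmonic, \eqref{E:Chain} shows that $|\nabla^{J-2}\Delta\psi|\lesssim R_J$. In case (a) it follows from Lemma \ref{L:Integrate} (c) that $\Delta\psi\in\Hs^{a-2}$, and then from Lemma \ref{L:Dirichlet} (a) that $\psi\in\Hs^a$. Returning to \eqref{E:Chain} we see that
\[ |\re(P\cdot DF)|\lesssim d^{a-J}\]
for all $D$ of large order $J$. Exchanging one factor $\partial/\partial x_j$ of $D$ for $\partial/\partial y_j$, or the reverse, multiplies $DF$ by $\pm i$. The imaginary part thus obeys the same bound.

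Hence the holomorphic vector field $Y=(DF)\circ G$ on $\Omega_2$ satisfies $|\partial r_2\cdot Y|\lesssim d_2^{a-J}$, and Lemma \ref{L:Flow} gives $(K_{a-1})$. The proof of (b) is the same, with $a=2-\e$ and Lemma \ref{L:Dirichlet} (b).
\epf

\begin{lemma}\label{L:Start}
$(K_{1+\gamma/2})$ holds.
\end{lemma}

\pf By Corollary \ref{C:Holder} and \eqref{E:r}, for every $\e>0$ a term of $R_J$ with $l$ factors is
\[ O\big((1+d^{m-l})\,d^{l-J-\e}\big).\]
The terms with $l\geq3$ are therefore $O(d^{2+\alpha-J-\e})$, and those with $l=2$ are $O(d^{2-J-\e})$. Thus Lemma \ref{L:Transverse} (b) applies.

We feed its conclusion back into the terms with $l=2$. If $J\geq3$ then $j_1\geq2$, and Lemma \ref{L:Hessian} bounds such a term by a multiple of
\[ d^\gamma\,\|D_1F\|_F\,|D_2F|\lesssim d^{2+\gamma-J-2\e}.\]
As $\gamma<\alpha$, we can now use Lemma \ref{L:Transverse} (a) with $a=2+\gamma/2$.
\epf

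\begin{prop}\label{P:High}
Suppose $s$ and $s'$ are not integers and $1<s<s'\leq\min\{s+\gamma,m-1\}$. If $(K_s)$ holds, then $\psi\in\Hs^{s'+1}(\Omega_1)$ and $(K_{s'})$ holds.
\end{prop}

\pf By Lemma \ref{L:Transverse} (a) it suffices to show that each term of $R_J$ is $O(d^{s'+1-J})$ when $J$ is large. Since $F\in\Hs^s$ with $s>1$, every factor satisfies $|D_iF|\lesssim d^{1-j_i}$. There are three cases.

If $l>m$ then $|\nabla^lr_2|\lesssim d_2^{m-l}$, and the term is $O(d^{m-J})$.

If $3\leq l<m$ then $\nabla^lr_2$ is bounded. Also $j_1\geq J/m$ is large, so $|D_1F|\lesssim d^{s-j_1}$. The term is $O(d^{s-1+l-J})$, and hence $O(d^{s+2-J})$.

If $l=2$ then $j_1\geq J/2$ is large. By Lemma \ref{L:Hessian} and $(K_s)$ the term is $O(d^\gamma d^{s-j_1}d^{1-j_2})=O(d^{s+\gamma+1-J})$.

Each of $m$, $s+2$ and $s+\gamma+1$ is at least $s'+1$, so we are done.
\epf

\section{Regularity of $F$ and Sharpness}\label{S:Main}

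We can now prove Theorem \ref{A}, in a form which records that the transverse component loses no regularity at all.

\begin{thm}\label{T:Main}
Under the hypotheses of Theorem \ref{A} we have $r_2\circ F\in C^m(\overline\Omega_1)$, and for all large $j$ and all $D$ of order $j$
\begin{equation}\label{E:Final}
\|DF(z)\|_{F(z)}\lesssim d(z)^{m-1-j}.
\end{equation}
Furthermore both conclusions of Theorem \ref{A} hold.
\end{thm}

\pf Choose non-integers $1+\gamma/2=s_0<s_1<\dots<s_N=m-1$ with gaps at most $\gamma$. Lemma \ref{L:Start} and $N$ applications of Proposition \ref{P:High} give $\psi\in\Hs^m$ and \eqref{E:Final}. Hence $F\in C^{m-1}(\overline\Omega_1)$. By symmetry $G\in C^{m-1}(\overline\Omega_2)$, and the two extensions are inverse to each other. This proves Theorem \ref{A} (a).

For (b) we may assume by symmetry that $\Omega_2$ is $M$-convex. Then \eqref{E:Final} and \eqref{E:Mconvex} give $|\nabla^jF|\lesssim d^{m-1+1/M-j}$ for large $j$. Lemma \ref{L:Integrate} shows that $F\in C^{m-1+1/M}(\overline\Omega_1)$. Since $F'$ is invertible on $\overline\Omega_1$, the inverse map has the same regularity.
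\epf

\begin{cor}
The Levi form of $\partial\Omega_1$ at $x$ has the same rank as the Levi form of $\partial\Omega_2$ at $F(x)$.
\end{cor}

\pf The function $\psi$ is of class $C^2$ on $\overline\Omega_1$ and comparable to $d$, so it is a defining function. The identities $\partial\psi=F^*\partial r_2$ and $\partial\bar\partial\psi=F^*\partial\bar\partial r_2$ extend to the boundary by continuity, and $F'(x)$ is invertible.
\epf

It remains to show that the exponents are optimal. As is usual in the strictly pseudoconvex case, we perturb a model domain by a shear that is singular at one boundary point.

\begin{exm}\label{X:Shear}
Write points of $\C^n$ as $(z,w)\in\C^{n-1}\times\C$ and fix a unit vector $e\in\C^{n-1}$. Make one of the choices
\[
\begin{array}{llll}
\text{(a)}&\phi(z)=\exp(2-1/|z|),&\lambda(t)=(1-\log t)^2,&f(w)=w^{m-1}(1-\log w)^{-2};\\[3pt]
\text{(b)}&\phi(z)=|z|^M,&\lambda(t)=t^{-1/M},&f(w)=w^{m-1+1/M}.
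\end{array}
\]
Here $\phi(0)=0$, $M$ is as in Theorem \ref{B} (b), and we use principal branches on $\re w>0$. For small $\e>0$ set
\[ \rho_1=\phi(z)+|w|^2-\re w,\qquad\Omega_1=\{\rho_1<0\},\]
\[ F(z,w)=(z+\e f(w)e,\,w),\qquad\Omega_2=F(\Omega_1).\]
On $\overline\Omega_1$ we have $|w|\leq1$ and $\phi\leq\frac14$. The function $\phi$ is smooth, and it is convex where $\phi\leq1$. Thus $\Omega_1$ is a bounded convex $C^\infty$ domain, real analytic in case (b). The map $F$ is a biholomorphism onto $\Omega_2$ and a homeomorphism of the closures.
\end{exm}

\begin{lemma}\label{L:Example}
For sufficiently small $\e$, the domain $\Omega_2$ of Example \ref{X:Shear} is convex with $C^m$ boundary.
\end{lemma}

\pf On $\Omega_1$ we have $\phi(z)\leq|w|$. Direct computation then gives, in both cases,
\begin{equation}\label{E:Ex}
|\nabla\phi(z)|\lesssim|w|\,\lambda(|w|),\qquad|f^{(j)}(w)|\lesssim\frac{|w|^{m-1-j}}{\lambda(|w|)}\qquad\text{on }\Omega_1.
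\end{equation}
For case (a), note that $|\nabla\phi|=\phi\,(2-\log\phi)^2$ and that $t(2-\log t)^2$ is increasing on $(0,1]$.

The function
\[ \rho_2=\rho_1\circ F^{-1}=\phi(z-\e f(w)e)+|w|^2-\re w\]
is negative on $\Omega_2$ and tends to zero at the boundary. Its real Hessian in a direction $(V,W)$ is at least $(2-\e|\nabla\phi|\,|f''|)\,|W|^2$. By \eqref{E:Ex} we have $|\nabla\phi|\,|f''|\lesssim|w|^{m-2}\leq1$, so for small $\e$ the function $\rho_2$ is locally convex on $\Omega_2$. On a segment contained in $\Omega_2$ it is therefore at most the larger of its values at the endpoints. It follows that the set of pairs of points joined by such a segment is closed, as well as open, in the connected set $\Omega_2\times\Omega_2$. Hence $\Omega_2$ is convex.

Next write
\[ \rho_2-\rho_1=-\e\int_0^1\nabla\phi\big(z-\theta\e f(w)e\big)\big(f(w)e\big)\,d\theta.\]
For $(z,w)\in\Omega_2$, the argument of $\nabla\phi$ is within $O(|w|)$ of the point $z-\e f(w)e$, at which \eqref{E:Ex} applies. The derivatives of this argument of order $j\geq1$ are $O(|w|^{1-j})$. Since $\lambda\geq1$, the derivatives of the first factor of every order $j\geq0$ are $O(|w|^{1-j}\lambda(|w|))$. The Leibniz rule and \eqref{E:Ex} now give
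\[ |\nabla^j(\rho_2-\rho_1)|\lesssim|w|^{m-j}\qquad\text{on }\Omega_2.\]
As $\re w>0$ on $\Omega_2$, we have $|w|\geq d_2$. Thus $\rho_2\in\Hs^m(\Omega_2)\subset C^m(\overline\Omega_2)$, and $\rho_2$ extends to a $C^m$ function on $\C^n$. Its gradient cannot vanish on $\partial\Omega_2$, because it is convex on $\overline\Omega_2$, zero on the boundary and negative inside. So it is a $C^m$ defining function near $\partial\Omega_2$.
\epf

\noindent\textbf{Proof of Theorem \ref{B}: } We use Example \ref{X:Shear}. Let $s_0=m-1$ in case (a) and $s_0=m-1+1/M$ in case (b). The segment $\{0\}\times[0,1]$ lies in $\overline\Omega_1$, and on it $f(w)=O(w^{s_0})$. If $F$ were of class $C^s$ with $s_0<s<\lceil s_0\rceil$, then Taylor's theorem would force $f(w)=O(w^s)$. This is false.

It remains to check that $\Omega_1$ is $M$-convex in case (b). For $x\in\Omega_1$ and a vector $X=(V,W)$ with $x\pm X\in\overline\Omega_1$,
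\[ 2|V|^M+2|W|^2\leq\rho_1(x+X)+\rho_1(x-X)-2\rho_1(x)\leq2|\rho_1(x)|\lesssim d(x).\]
Hence $|X|\lesssim d(x)^{1/M}$, as required.
\epf

\appendix
\section{Function Space Results}

We record here the standard facts about the spaces $\Hs^a$ that were used above.

\begin{lemma}\label{L:Integrate}
Let $\Omega$ be any bounded convex domain and let $f\in C^\infty(\Omega)$.
\begin{enumerate}
\item If $a\neq0$ and $|\nabla f|\lesssim1+d^{a-1}$, then $|f|\lesssim1+d^a$.
\item If $0<a<1$ and $|\nabla f|\lesssim d^{a-1}$, then $f\in C^a(\overline\Omega)$.
\item If $a$ is not an integer and $|\nabla^jf|\lesssim d^{a-j}$ for all large $j$, then $f\in\Hs^a(\Omega)$. If also $a>0$, then $\Hs^a(\Omega)\subset C^a(\overline\Omega)$.
\end{enumerate}
\end{lemma}

\pf Fix $z_*\in\Omega$ and put $z_t=z+t(z_*-z)$ for $0\leq t\leq1$. Since $d$ is concave, $d(z_t)\gtrsim d(z)+t$. Integrating along this segment proves (a).

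For (b), take $z,z'\in\Omega$ and $t=|z-z'|/\operatorname{diam}\Omega$. Integrate from $z$ to $z_t$, from there to $z_t'$, and then to $z'$. On the middle segment $d\gtrsim t$, so each of the three contributions is $O(t^a)$.

The first statement in (c) follows from repeated use of (a). The second follows by applying (b) to $\nabla^{\lfloor a\rfloor}f$.
\epf

\begin{lemma}\label{L:Dirichlet}
Let $\Omega$ be a bounded convex domain with $C^m$ boundary. Suppose $\psi\in C(\overline\Omega)\cap C^\infty(\Omega)$ vanishes on $\partial\Omega$.
\begin{enumerate}
\item If $2<a\leq m$, $a$ is not an integer and $\Delta\psi\in\Hs^{a-2}$, then $\psi\in\Hs^a$.
\item If $\Delta\psi\in\Hs^{a-2}$ for every $a\in(1,2)$, then $\psi\in\Hs^a$ for every $a\in(1,2)$.
\end{enumerate}
\end{lemma}

\pf In case (a) we have $\Delta\psi\in C^{a-2}(\overline\Omega)$. The global Schauder theorem (\cite{GT}, Theorem 6.19) gives $\psi\in C^a(\overline\Omega)$.

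In case (b) we have $\Delta\psi\in L^p(\Omega)$ for all $p<\infty$. The Dirichlet problem with this right hand side has a solution in $W^{2,p}(\Omega)$ (\cite{GT}, Theorem 9.15), which for large $p$ equals $\psi$ by the maximum principle. By Sobolev embedding, $\psi\in C^a(\overline\Omega)$ for all $a<2$.

In either case fix $z$, and let $T$ be the Taylor polynomial of $\psi$ at $z$ of degree $\lfloor a\rfloor$. On the ball of radius $d(z)/2$ about $z$,
\[ |\psi-T|\lesssim d(z)^a,\qquad|\nabla^j\Delta(\psi-T)|\lesssim d(z)^{a-2-j}\quad(j\geq0).\]
The second bound comes from Taylor's formula when $j<a-2$, and from the hypothesis otherwise. Rescaling the ball to unit size and applying the interior estimates for Poisson's equation, we obtain $|\nabla^j\psi(z)|\lesssim d(z)^{a-j}$ for all $j>a$.
\epf

\end{document}
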